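\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\ns}{X_{\rm ns}^+}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\begin{document}

\title[Mod $p$ representations in large degree]{Mod $p$ representations of elliptic curves over number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

An elliptic curve $E$ over a number field $k$ of degree $d$ has, for each prime $p$, a representation
$$
\bar\rho_p:\Gal(\bar k/k)\longrightarrow \operatorname{Aut}E[p]\cong\GL_2(\F_p).
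$$
If $E$ has no complex multiplication (CM), Serre \cite{Ser} proved that the image contains $\SL_2(\F_p)$ for large $p$, and asked for a bound independent of $E$. For $p\ge5$ this containment lifts to the $p$-adic representation; over $\Q$, the failure of lifting at $p=2$ is described in \cite{DD}.

Mazur \cite{Maz} and Bilu--Parent \cite{BP} reduced Serre's question over $\Q$ to the normaliser of a non-split Cartan subgroup. Turcas \cite{Tur} has derived a bound depending only on $d$ from the Bombieri--Lang conjecture, of which proofs have just been announced (\cite{OAI}, and see \cite[\S1.4]{Tur}). He also reports Alp\"oge's announcement that, for an explicit constant $C$,
$$
p>Cd^4\quad\Longrightarrow\quad \operatorname{Im}\bar\rho_p\supset\SL_2(\F_p).
$$
The exponent cannot be less than $1$, as every curve acquires a $p$-isogeny in degree at most $p+1$. For $d$ between $p^{1/4}$ and a small multiple of $p$, it follows from Faltings' theorem that there are only finitely many exceptional $j$-invariants \cite{Fre,Abr}, but that argument gives no bound for their heights. We prove a polynomial bound for $d$ up to $p^{1/2-\varepsilon}$, apart from two isogeny classes. None of the announced results is used.

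Say that two elliptic curves over $\bar\Q$ are \emph{in the same class} if one is isogenous to a Galois conjugate of the other. Write $h$ for the absolute logarithmic height. All constants below are effective.

\begin{theorem}\label{main}
There are absolute constants $c,c'$ such that the following holds for $\varepsilon>0$ and all primes $p>p_0(\varepsilon)$. Consider the non-CM elliptic curves over number fields of degree at most $p^{1/2-\varepsilon}$.
\begin{enumerate}
\item Those with $h(j)>p^c$ and $\operatorname{Im}\bar\rho_p$ in a Borel subgroup or the normaliser of a split Cartan subgroup are all in the same class.
\item Those with $h(j)>p^c$ and $\operatorname{Im}\bar\rho_p$ in the normaliser of a non-split Cartan subgroup are all in the same class.
\item For every other curve, either $\operatorname{Im}\bar\rho_p\supset\SL_2(\F_p)$, or $h(j)\le p^c$ and the adelic image has index at most $p^{c'}$ in $\GL_2(\hat\Z)$.
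\end{enumerate}
\end{theorem}

This falls short of the implication displayed above with $2+\varepsilon$ in place of $4$: we exclude neither the two classes nor the curves of small height.

The main tool is a form of Vojta's inequality which holds for all endomorphisms of the Jacobian at once, for points of any degree, and without a gap between their heights. Let $X$ be a curve of genus $g\ge2$ over a number field $k$, with Jacobian $J$. Let $\beta:X\to\mathbb P^1$ be a $k$-morphism of degree $n$, unramified outside $\{0,1,\infty\}$. Put
$$
h(x)=h(\beta(x)),\qquad \tilde h(x)=2h(x)/n .
$$
We identify $x$ with the class of $x-K_X/(2g-2)$ in $J(\bar k)\otimes\Q$. Let $\langle\,,\rangle$ and $|\cdot|^2$ be the N\'eron--Tate pairing and height attached to twice the theta divisor. On $\End_k(J)\otimes\R$ put $(S,T)=\Tr(S^\dagger T)$ and $\|T\|^2=(T,T)$, where $\dagger$ is the Rosati involution and $\Tr 1=g$. For $x,y\in X(k)$ of positive height, define $\kappa(x,y)\in\End_k(J)\otimes\R$ by
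$$
\langle x,Ty\rangle=(\kappa(x,y),T)\,\sqrt{\tilde h(x)\tilde h(y)}\qquad\text{for all }T.
$$
If $C\subset X\times X$ is an irreducible curve, let $\pi_1,\pi_2$ be the projections from its normalisation, $e_1,e_2$ their degrees, and $T_C=\pi_{1*}\pi_2^*$.

\begin{theorem}\label{vojta}
There is an absolute constant $c$ with the following property. Let $x,y\in X(k)$ have $h(x),h(y)>n^c$, and put $\kappa=\kappa(x,y)$. If $\|\kappa\|>2$, then $(x,y)$ lies on a geometrically irreducible curve $C$ with
$$
1\le e_1,e_2\le \frac{4g}{\|\kappa\|^2}\qquad\text{and}\qquad
\Big\|\kappa-\frac{T_C}{\sqrt{e_1e_2}}\Big\|\le\frac12 .
$$
\end{theorem}

The proof follows the method of Vojta \cite{Voj} and Faltings \cite{Fal2}, with Yuan's inequality in place of Siegel's lemma as in \cite{Yua2}. Inequalities of Vojta type involving endomorphisms go back to R\'emond \cite{Rem}. What matters here is the constant $2$, the bidegree of $C$, and the polynomial threshold.

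For Theorem \ref{main} we use the quotients of rank one over the Hecke algebra, which Dogra and Le Fourn \cite{DL} used for quadratic Chabauty. On these quotients any two rational points are proportional, and this will force $\kappa$ to be large.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{inertia} below the projective image is not $A_4$, $S_4$ or $A_5$. So (3) follows from Dickson's classification and Lombardo's bound for the adelic index, which is polynomial in the degree and the height \cite[Cor.~9.3]{Lom}. A curve in (1) has a $p$-isogeny over a quadratic extension. After halving $\varepsilon$, it therefore suffices to consider non-CM points of degree at most $d=p^{1/2-\varepsilon}$ on
$$
X=X_0(p)\quad\text{or}\quad X=\ns(p),
$$
with $\beta=j/1728$ and $n=p+1$ or $p(p-1)/2$.

In the second case $J$ is isogenous to the $w_{p^2}$-invariant new part of $J_0(p^2)$ \cite{Che}. In both cases $\End_\Q(J)\otimes\Q$ is a product of totally real fields of total degree $g$. Over $\R$ it has an orthonormal basis of idempotents $e_f$, indexed by newforms. Put $\langle x,y\rangle_f=\langle x,e_fy\rangle$ and $\kappa_f=(\kappa,e_f)$, so that $\sum_f\kappa_f^2\le\|\kappa\|^2$.

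Call $y$ a \emph{translate} of $x$ if it is obtained from $x$ by transporting the level structure along a cyclic isogeny of degree prime to $p$, possibly followed by $w_p$ when $X=X_0(p)$. For squarefree $m$ let $T_m$ be the corresponding irreducible correspondence, with $T_p=w_p$ on $X_0(p)$. Let $\phi_f(m)$ be its eigenvalue on $f$ divided by its degree. Then $\phi_f$ is multiplicative, and $|\phi_f(\ell)|\le2\sqrt\ell/(\ell+1)$ for primes $\ell\ne p$. Put
$$
\mathcal A=\{f:\ \dim e_f(J(\Q)\otimes\R)\le1,\text{ and }\phi_f(p)=1\text{ if }X=X_0(p)\}.
$$

Suppose that $x$ and $y$ have height greater than $p^c$, and that no conjugate of $y$ is a translate of $x$.

We first move $x$ to a central position, as Elkies does for $\Q$-curves \cite{Elk}. The translates of $x$ are the vertices of a restricted product of trees $\mathcal T_\ell$. Here $\mathcal T_\ell$ is $(\ell+1)$-regular for $\ell\ne p$, and $\mathcal T_p$ is an edge or a point. The stabiliser of this set in $\Gal(\bar\Q/\Q)$ preserves degrees of isogenies, so it acts on each $\mathcal T_\ell$. It fixes the centre of the finite orbit of $x_\ell$, which is a vertex or the midpoint of an edge. Let $x'_\ell$ be this vertex, or the end of this edge nearer to $x_\ell$. The resulting translate $x'$ is defined over $\Q(x)$.

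The degree of the isogeny from $x$ to $x'$ divides the product of the degrees of the cyclic isogenies from $x$ to its conjugate translates. Each of these is at most $(d\,h(x))^{O(1)}$ by \cite{GR}. Faltings heights of isogenous curves differ by at most half the logarithm of the degree, so $h(x')\ge h(x)/2$ if $c$ is large.

Replace $x$ by $x'$, and do the same for $y$. The conjugates of $x$ that are translates of $x$ now correspond bijectively to the elements $m$ of a finite group $\mathcal W$ of squarefree integers modulo squares. The conjugate attached to $m$ lies in $T_mx$, and $m$ records which central edges are flipped.

We claim that for some $\eta\gg_\varepsilon d^{-\varepsilon}$,
\begin{equation}\label{U}
\sum_{m\in\mathcal W}\phi_f(m)\ge\eta\qquad\text{for all }f\in\mathcal A.
\end{equation}
As $\phi_f(p)=1$, we may remove the factor $p$ from every $m$. Let $|\mathcal W|=2^s\le d$, and let $\epsilon_\ell=\pm1$ be independent random signs with means $\phi_f(\ell)$. The sum is $2^s$ times the probability that $\prod_{\ell\mid m}\epsilon_\ell=1$ for all $m\in\mathcal W$. Choose $s$ primes $\ell_i$ whose valuations are coordinates on $\mathcal W$. Whatever the other signs are, exactly one choice of the $\epsilon_{\ell_i}$ meets these conditions. So the sum is at least $\prod_i(1-|\phi_f(\ell_i)|)\gg_\varepsilon2^{-\varepsilon s}$, which proves \eqref{U}.

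Let $d_x$ be the degree of $x$, and let $\tr x\in J(\Q)\otimes\Q$ be the sum of its conjugates. Applying Lemma \ref{pairs} to each pair of conjugates gives
$$
\frac{\langle\tr x,\tr x\rangle_f}{\tilde h(x)}=d_x\sum_{m\in\mathcal W}\phi_f(m)+r_f,
\qquad \sum_fr_f^2\le(31d_x^2)^2 .
$$
By \eqref{U}, the left side is at least $\eta d_x/2$ for all but $(62d/\eta)^2$ forms $f\in\mathcal A$. The same holds for $y$. For $f\in\mathcal A$ the vectors $e_f\tr x$ and $e_f\tr y$ are proportional. So for all but $O(d^2/\eta^2)$ of these forms,
$$
\langle\tr x,\tr y\rangle_f^2\ge\tfrac14\eta^2d_xd_y\,\tilde h(x)\tilde h(y).
$$
On the other hand, Lemma \ref{pairs}(1) gives
$$
\sum_f\langle\tr x,\tr y\rangle_f^2\le(30d_xd_y)^2\,\tilde h(x)\tilde h(y).
$$
Hence $|\mathcal A|\ll d^2/\eta^2\ll_\varepsilon p^{1-\varepsilon}$, contradicting Lemma \ref{rank} for large $p$. It remains to prove the four lemmas that follow, and Theorem \ref{vojta}.
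\end{proof}

The first lemma is standard (cf.\ \cite[\S1]{Ser}).

\begin{lemma}\label{inertia}
If $E$ is defined over a number field of degree $D$ and $p>40D$, the projective image of $\bar\rho_p$ has an element of order greater than $5$.
\end{lemma}

\begin{proof}
Pass to a local field above $p$, of ramification index $e\le6D$, over which $E$ is semistable. If the reduction is ordinary or multiplicative, the ratio of the two characters of inertia is cyclotomic, and has order at least $(p-1)/e$.

If it is supersingular, consider the Newton polygon of $[p]$ on the formal group. Suppose all non-zero $p$-torsion points have valuation $e/(p^2-1)$. Then inertia contains an element of order at least $(p^2-1)/e$, whose projective order is at least $(p+1)/e$. Otherwise some point has valuation $a/(p^2-p)$ with $0<a<e$, and inertia contains an element of order $p$.
\end{proof}

\begin{lemma}\label{rank}
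For large $p$ we have $|\mathcal A|\gg p$.
\end{lemma}

\begin{proof}
If $L(f,s)$ vanishes to order at most one at $s=1$, then $\operatorname{rank}A_f(\Q)\le\dim A_f$, by Gross--Zagier and Kolyvagin--Logachev (\cite{KL}, \cite[Appendix]{DL}). For $X_0(p)$, a positive proportion of the $L(f,s)$ have a simple zero \cite{KM}, and for these $w_p$ acts as $1$.

Let $X=\ns(p)$. Let $A\subset J$ be the abelian subvariety of dimension $|\mathcal A|$ cut out by $\mathcal A$, and suppose $\dim A\le p$. There are $3(p-1)$ discriminants $\Delta$ with
$$
-48p\le\Delta<0,\qquad \Delta\equiv1\bmod8,\qquad (\tfrac\Delta p)=-1 .
$$
For each, take a curve with CM by the order $\mathcal O$ of discriminant $\Delta$, with Cartan subgroup $(\mathcal O/p)^\times$. Let $y_\Delta$ be the sum of the conjugates of this point of $X$. Its degree is at most twice the class number, so is $O(p^{2/3})$.

The divisor $(T_3-4)y_\Delta$ has degree zero. By the Gross--Zagier formula of \cite[Thm.~1.2]{YZZ}, its $f$-component vanishes unless $L(f,s)$ has order at most one. So its image in $(J/A)(\Q)$ is torsion. Rational torsion injects modulo $3$, and is therefore killed by $T_3-4$ by the Eichler--Shimura relation. Hence the class of $E_\Delta=(T_3-4)^2y_\Delta$ lies in $A(\Q)$.

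Now $|A(\F_2)|\le(1+\sqrt2)^{2p}<2^{3(p-1)}$. So some non-trivial combination $\sum c_\Delta E_\Delta$ with $c_\Delta\in\{0,\pm1\}$ is principal on $X_{\F_2}$. It is not the zero divisor there. Indeed, let $|\Delta|$ be maximal with $c_\Delta\neq0$. The points of discriminant $81\Delta$ come only from $T_3^2y_\Delta$, and they occur with a single sign. All the orders involved are split at $2$, so by Deuring's theorem they are still the endomorphism rings after reduction.

Thus $X_{\F_2}$ has a non-constant function of degree $O(p^{5/3})$, and $|X(\F_4)|\ll p^{5/3}$. But, as in \cite{Ogg}, there are at least $n/12$ supersingular points. They are all defined over $\F_4$, where Frobenius is the scalar $-2$. This is a contradiction for large $p$.
\end{proof}

The idea of the next lemma, to make a correspondence commute with a Hecke operator by means of the gonality, is used for automorphisms in \cite{KeM}.

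\begin{lemma}\label{rigid}
Let $C\subset X\times X$ be an irreducible curve over $\C$ with $e_1,e_2\ge1$ and $18e_1$ less than the gonality of $X_\C$. Then $C$ is the image of the graph of some $\gamma\in\GL_2^+(\Q)$ acting on the upper half plane.
\end{lemma}

\begin{proof}
First, $P=T_2^2$ is central in $\End(J_\C)$. For $X_0(p)$ this ring is commutative \cite{Rib1}. For $\ns(p)$, we treat the CM and non-CM parts of $J$ separately, as there are no homomorphisms between them.

Homomorphisms between non-CM factors come from twists \cite{Rib2}. The twisting characters are quadratic, since all the forms have trivial character, and they are unramified outside $p$. So these homomorphisms are defined over a quadratic field. Modulo $2$ they commute with the square of Frobenius, and hence with $P$.

The CM forms of level $p^2$ come from the canonical Hecke characters of $\Q(\sqrt{-p})$, $p\equiv3\bmod4$, which have root number $(\frac2p)$ \cite{Gro}. Those in $J$ have root number $-1$. So $2$ is inert, and $T_2=0$ on the CM part.

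Write $Cx=\pi_{2*}\pi_1^*x$. For any $x,x_0$, the effective divisors $CPx+PCx_0$ and $PCx+CPx_0$ are linearly equivalent and have degree $18e_1$. They are therefore equal. So $CPx-PCx$ is independent of $x$. For general $x$ its support avoids any given finite set, and hence $CP=PC$.

It follows that $C(\text{cusps})$ is a finite $P$-stable set. A non-cuspidal point has an infinite $P$-orbit, so this set consists of cusps.

For $x$ near a cusp, let $\delta(x)=\operatorname{Im}\tau$, where $j(x)=j(\tau)$ and $\tau$ is in the standard fundamental domain. On each of the finitely many branches of $C$ above the cusps, the points $(x,x')$ satisfy $|\delta(x')-a\delta(x)|\le B$, for some $a>0$ depending on the branch and some constant $B$. Let $\alpha$ be the largest $a$, and take $(x,x')$ on a branch with $a=\alpha$ and $\delta(x)$ large.

The divisor $Px$ contains one point $x^+$ with $\delta(x^+)=4\delta(x)$, and its other points have $\delta\le\delta(x)$. Since $x'^+\in PCx=CPx$, the maximality of $\alpha$ forces $(x^+,x'^+)\in C$, again on a branch with $a=\alpha$. Iterating, we get $4^i|\delta(x')-\alpha\delta(x)|\le B$ for all $i$. So $\delta(x')=\alpha\delta(x)$, and this branch is given by $\tau'=\alpha\tau+t$ with $t\in\R$.

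Thus $C$ is the image of the graph of some $\gamma\in\GL_2^+(\R)$. As $e_1$ and $e_2$ are finite, $\gamma$ commensurates $\SL_2(\Z)$, and so is rational up to a scalar.
\end{proof}

\begin{lemma}\label{pairs}
Let $p>p_0(\varepsilon)$. Let $x,y\in X$ be non-CM points of degree at most $d$ and height greater than a sufficiently large absolute power of $p$. Put $\kappa=\kappa(x,y)$, computed over $k=\Q(x,y)$.
\begin{enumerate}
\item If $y$ is not a translate of $x$, then $\sum_f\kappa_f^2\le30^2$.
\item If $y\in T_mx$ with $m$ squarefree, then $\sum_f(\kappa_f-\phi_f(m))^2\le31^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\|\kappa\|>30$, and let $C$ be the curve of Theorem \ref{vojta}, so that $e_i\le g/225$. We have $g\le n/11$, and the gonality is at least $7n/800$ \cite{Abr}. So Lemma \ref{rigid} applies. In particular the elliptic curves of $x$ and $y$ are related by a cyclic isogeny, of degree at most $ne_1<n^4$.

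(1) We show that $y$ is then a translate of $x$. On $X_0(p)$, let $I\subset\GL_2(\Q_p)$ be the Iwahori subgroup. The index $[I:I\cap\gamma^{-1}I\gamma]$ is a power of $p$ and is at most $e_1<p$. So $\gamma$ normalises $I$, which is the assertion.

On $\ns(p)$, the kernel of the isogeny is defined over $k$, since the curves have no CM. As $[k:\Q]\le d^2<p/40$, Lemma \ref{inertia} gives an element of $\Gal(\bar k/k)$ of projective order greater than $2$. It lies in every Cartan subgroup whose normaliser contains it. So it acts irreducibly, and it determines the Cartan subgroup. Hence the degree of the isogeny is prime to $p$, and the isogeny respects the level structures.

(2) Suppose $m<n^4$. The modular polynomial $\Phi_m$ has degree and height $n^{O(1)}$ \cite{Coh}, and $\Phi_m(j(x),\cdot)$ has simple roots because $x$ is non-CM. So Lemma \ref{curve}(2) below applies to $C=T_m$, and gives the claim with $\frac12$ in place of $31$.

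If $m\ge n^4$, then $\|\kappa\|\le30$ by the first paragraph. Also $\sum_f\phi_f(m)^2\le1$, since $\phi_f(m)\ll(m/p)^{-1/3}$.
\end{proof}

We return to the general setting of Theorem \ref{vojta}; note that $g\le n$ and $n\ge3$. Sums over the places $v$ of $k$ carry the weights $[k_v:\Q_v]/[k:\Q]$. We use adelic $\Q$-line bundles \cite{Zha}. Arithmetic intersection numbers are divided by $[k:\Q]$ and written with bars, and $h_W$ is the height attached to $W$.

Let $L_1,L_2$ be the pull-backs of $\mathcal O(1)$ to $X\times X$, with the metrics that give $h(x)$ and $h(y)$. For a quadratic form $q$ on $J\times J$ given by rational endomorphisms, let $[q]$ be the pull-back of the corresponding symmetric bundle with its canonical metric. It is nef if $q\ge0$. With the notation for curves introduced above,
\begin{gather*}
[|Tx|^2]\cdot C=2e_1\|T\|^2,\qquad [|Ty|^2]\cdot C=2e_2\|T\|^2,\\
[\langle x,Ty\rangle]\cdot C=2(T_C,T),\qquad [\langle x,Ty\rangle]^2=-2\|T\|^2 .
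\end{gather*}
Put $H=[|x|^2+|y|^2]+L_1+L_2$. Say that $W=[q]+a_1L_1+a_2L_2$ has \emph{size at most $D$} if $|a_i|\le D$ and $|q|\le D(|x|^2+|y|^2)$ as forms. Then $DH\pm W$ are nef.

Call a non-zero section $s$ of $\nu W$ \emph{$B$-small} if $\sum_v\log\sup\|s\|_v\le\nu B$. For nef $M,N$ on a projective variety of dimension $m$, Yuan's inequality states that $\widehat{\rm vol}(M-N)\ge\bar M^{m+1}-(m+1)\bar M^m\bar N$ (\cite[Thm.~2.2]{Yua1}, \cite[Thm.~5.2.2]{YZ}). Scaling the archimedean metrics of $M$ by $e^{-B}$ gives the following.

\smallskip\noindent
$(*)$ \emph{If $\delta=M^m-mM^{m-1}N>0$ and $B>\bar M^m\bar N/\delta$, then $\nu(M-N)$ has a $B$-small section for arbitrarily large $\nu$.}
\smallskip

For a non-zero polynomial $G$ over $k$, let $\mu(G)$ be the sum of the logarithms of its Gauss norms at the finite places and its Mahler measures at the infinite ones. This is non-negative and additive in products. It differs from the usual projective height by $O(\deg G)$. For the rest of the paper $z=(x,y)$, $\xi=(\beta(x),\beta(y))$, and $t_i=u_i-\xi_i$, where $u_1,u_2$ are the coordinates on $\mathbb P^1\times\mathbb P^1$.

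\begin{proof}[Proof of Theorem \ref{vojta}]
We use Lemmas \ref{local} and \ref{curve} below. By symmetry assume $\lambda=h(x)/h(y)\le1$. As $\|\kappa\|>2$, there is $T\in\End_k(J)\otimes\Q$ with
$$
\langle x,Ty\rangle>2\|T\|\sqrt{\tilde h(x)\tilde h(y)} .
$$
Scale it so that $b=\|T\|^2=\theta^2g^2\lambda$ with $0.9\le\theta\le1$. Put
$$
M=[|x-Ty|^2],\qquad N=(1-\tfrac2g)[|Ty|^2],\qquad W=M-N .
$$
By Lemma \ref{curve}(3),
\begin{equation}\label{neg}
h_W(z)\le g\tilde h(x)\,(1.1-4\theta+2.2\,\theta^2)\le-2h(x)/n .
\end{equation}

Since $N^2=0$, we have $M^2-2MN=W^2=2\cdot2g\cdot\frac{4b}g-8b=8b$. The bundle $M$ has size $n^{O(1)}$ and $N$ has size at most $b$. So $\bar M^2\bar N\le b\,n^{O(1)}$ by Lemma \ref{local}(1). By $(*)$ there is an $n^{O(1)}$-small section $s$ of $\nu W$, with $\nu$ large. By \eqref{neg} and Lemma \ref{local}(2), if $c$ is large then every monomial $t_1^{i_1}t_2^{i_2}$ in the expansion of $s$ at $z$ satisfies
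\begin{equation}\label{index}
i_1+i_2/\lambda\ge\nu/(3n).
\end{equation}

Let $G\in k[u_1,u_2]$ define the push-forward of $\dv s$ under $\beta\times\beta$. This map is \'etale at $z$, so the expansion of $G$ at $\xi$ also satisfies \eqref{index}. The partial degrees of $G$ are at most $\nu W\cdot L_2=2gn\nu$ and $\nu W\cdot L_1\le4gn\lambda\nu$. Also
$$
\mu(G)=\bar L_1\bar L_2\cdot\dv s
=\nu\bar L_1\bar L_2\bar W+\sum_v\int\log\|s\|_v\,c_1(\bar L_1)c_1(\bar L_2)\le\nu\,n^{O(1)} .
$$

Put $d_1=4gn\nu$ and $d_2=\lceil\lambda d_1\rceil\le2\lambda d_1$. The index of $G$ at $\xi$ with respect to $(d_1,d_2)$ is at least $\iota=1/(24gn^2)$. Roth's lemma \cite[Lemma 6.3.7]{BG} bounds this index by $4\sqrt\sigma$, provided that
$$
\sigma\le\tfrac12,\qquad d_2\le\sigma d_1,\qquad \min_i d_ih(\xi_i)\ge(h(G)+8d_1)/\sigma .
$$
Take $\sigma=(\iota/5)^2$. The last condition holds for large $c$, since $d_2h(y)\ge d_1h(x)$. So the second one must fail, and $\lambda\ge n^{-O(1)}$.

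By \eqref{index}, $G$ now has multiplicity at least $\nu n^{-O(1)}$ at $\xi$. Multiplicity, degree and $\mu$ are all additive. So some $k$-irreducible factor $G_0$ of $G$ has multiplicity $m\ge1$ at $\xi$, and
$$
\deg G_0+\mu(G_0)\le n^{O(1)}m .
$$
If $G_0$ involved only one variable it would be linear, and $h(x)$ or $h(y)$ would be at most $n^{O(1)}$. So it involves both.

Let $R(u_1)\ne0$ be the resultant of $G_0$ and $\partial G_0/\partial u_2$ with respect to $u_2$. Sylvester's determinant gives
$$
\mu(R)\ll\deg G_0\,(\mu(G_0)+\deg G_0)\le n^{O(1)}m^2 .
$$
If $\partial G_0/\partial u_2$ vanished at $\xi$, then $\xi_1$ would be a root of $R$ of order at least $\max(1,m(m-1))\ge m^2/2$. This would give $h(x)\le2\mu(R)/m^2\le n^{O(1)}$. So the derivative does not vanish, $m=1$, and $\deg G_0+\mu(G_0)\le n^{O(1)}$.

Lemma \ref{curve}(2) now gives a curve $C$ through $z$ with $\|\kappa-T_C/\sqrt{e_1e_2}\|\le\frac12$. It remains to bound its bidegree. We have $C^2=2e_1e_2-2\|T_C\|^2$. By adjunction and Riemann--Hurwitz,
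$$
C^2+(2g-2)(e_1+e_2)\ge(2g-2)\max(e_1,e_2).
$$
Therefore
$$
(\|\kappa\|-\tfrac12)^2e_1e_2\le\|T_C\|^2\le e_1e_2+(g-1)\min(e_1,e_2).
$$
As $(\|\kappa\|-\frac12)^2-1\ge\|\kappa\|^2/4$, we get $\max(e_1,e_2)\le4g/\|\kappa\|^2$. The two remaining lemmas complete the proof.
\end{proof}

\begin{lemma}\label{local}
Let $x,y\in X(k)$ with $\beta(x),\beta(y)\notin\{0,1,\infty\}$.
\begin{enumerate}
\item We have $|x|^2\le n^{O(1)}(h(x)+1)$ and $\bar H^3\le n^{O(1)}$.
\item Let $W$ have size at most $D$, and let $s$ be a $B$-small section of $\nu W$. Let $t_1^{i_1}t_2^{i_2}$ be minimal for divisibility among the monomials in the expansion of $s$ at $z$. Then
$$
-\nu h_W(z)\le\nu(B+O(D))+i_1\big(2h(x)+O(n^2)\big)+i_2\big(2h(y)+O(n^2)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
At each place $v$, the map $\beta$ is finite \'etale over the open disc of radius $\min(1,|\xi_1|_v,|\xi_1-1|_v)$ about $\xi_1$. If $v$ is infinite, let $r_v(x)$ be half this radius. If $v\mid\ell$, let $r_v(x)$ be this radius when $\ell>n$, and $\ell^{-n}$ times it when $\ell\le n$. By Dwork and Robba \cite[Thm.~3.1]{DR}, the cover splits over the disc of radius $r_v(x)$ at the finite places.

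So for every $v$ there is a section $\varphi_v$ of $\beta$ on $|t_1|_v<r_v(x)$ with $\varphi_v(0)=x$. At infinite places it extends to twice the radius. Moreover
$$
\sum_v\log\frac1{r_v(x)}\le2h(x)+O(n^2).
$$

Extend $k$ so that $X$ has a semistable minimal regular model. For finite $v$, the image of $\varphi_v$ is an open disc in $X^{\rm an}$, so it misses the skeleton \cite[Thm.~4.22]{BPR}. It therefore lies in the residue disc of $x$.

For infinite $v$, the map $\varphi_v$ is injective. If $\omega_1,\dots,\omega_g$ are orthonormal holomorphic differentials, the mean value inequality applied to their unit linear combinations gives
\begin{equation}\label{berg}
\sum_i|\varphi_v^*\omega_i/dt_1|^2\ll r_v(x)^{-2}\qquad\text{on }|t_1|\le r_v(x).
\end{equation}

(1) Let $\omega$ be the Arakelov dualising sheaf. The Hodge index theorem, adjunction and $\omega^2\ge0$ \cite{Fal1} give
$$
|x|^2\le-\Big(x-\frac\omega{2g-2}\Big)^2\le2\,\omega\cdot x=2\sum_v\log\|\varphi_v'(0)\|_v .
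$$
At a finite place the Schwarz lemma bounds the summand by $\log(1/r_v(x))$.

At an infinite place, let ${\rm gr}$ be the Arakelov--Green function. The summand is the value at $0$ of ${\rm gr}(x,\varphi_v(t))-\log|t|$. By Jensen's formula and \eqref{berg}, it is at most $\sup{\rm gr}+\log(1/r_v(x))+O(1)$. Finally $\sup{\rm gr}\ll n^5$ by \cite[Thm.~3.4.5]{Jav}. This proves the first bound.

Taking $\beta(x)$ and $\beta(y)$ to be roots of unity gives a Zariski dense set of points with $h_H\le n^{O(1)}$. Zhang's inequality \cite[Thm.~1.10]{Zha} then gives the second bound.

(2) On the product of the discs at $x$ and $y$, the bundle $\nu W$ has a frame whose norm is constant if $v$ is finite, and varies by a factor $e^{O(\nu D)}$ if $v$ is infinite. For $L_1$ and $L_2$ this is clear.

For $[q]$ at a finite place, the product of the residue discs maps into a residue class of the N\'eron model of $J\times J$, where the canonical metric is a model metric. At an infinite place, use the Appell--Humbert frame on the Lie algebra. The logarithm of its norm is a Hermitian form, and by \eqref{berg} the discs lift to a ball of radius $O(1)$.

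By minimality, the coefficient of $t_1^{i_1}t_2^{i_2}$ is a well-defined non-zero element of the fibre of $\nu W$ at $z$. Cauchy's inequality bounds its $v$-adic norm by $\sup\|s\|_v\,r_v(x)^{-i_1}r_v(y)^{-i_2}$, times $e^{O(\nu D)}$ if $v$ is infinite. The sum of the logarithms of these norms is $-\nu h_W(z)$.
\end{proof}

\begin{lemma}\label{curve}
Let $D\ge n$, and let $G\in k[u_1,u_2]$ be irreducible, involve both variables, and satisfy $\deg G+\mu(G)\le D$. Let $x,y\in X(k)$ with $h(x)\ge1$ and $\beta(y)\notin\{0,1,\infty\}$. Suppose that $G(\xi)=0$ and $\partial G/\partial u_2(\xi)\ne0$. Let $C$ be the unique geometric component through $z$ of the preimage of $G=0$.
\begin{enumerate}
\item If $W$ has size at most $D$, then
$$
\Big|h_W(z)-\frac{W\cdot C}{L_1\cdot C}\,h(x)\Big|\le\frac{h(x)}D+D^{O(1)} .
$$
\item If $h(x)>D^{c_1}$, then $\|\kappa(x,y)-T_C/\sqrt{e_1e_2}\|\le\frac12$.
\item Independently of $G$, if $h(x)>n^{c_1}$ then $|Tx|^2\le1.1\,\|T\|^2\tilde h(x)$ for all $T$.
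\end{enumerate}
Here $c_1$ is an absolute constant.
\end{lemma}

\begin{proof}
(1) The curve $C$ is defined over $k$, is smooth at $z$, and has $1\le e_i\le nD$. Put $a=W\cdot C/L_1\cdot C$ and
$$
W'=\pm(W-aL_1)+L_1/D .
$$
Then $W'$ has size $D'=D^{O(1)}$ and $W'\cdot C\ge1/D$. It is enough to prove that $h_{W'}(z)\ge-D^{O(1)}$.

By Lemma \ref{local}(1), all but finitely many of the points of $C$ whose first coordinate lies above a root of unity have $h_H\le D^{O(1)}$. So $\bar H^2\cdot C\le D^{O(1)}$ by Zhang's inequality. Apply $(*)$ on $C$ with $M=W'+D'H$ and $N=D'H$. This gives a $D^{O(1)}$-small section $s$ of $\nu W'|_C$. Let $i$ be its order at $z$. Heights for $L_1$ are non-negative, so
\begin{equation}\label{bez}
i\,h(x)\le\bar L_1\cdot\dv s\le\nu D^{O(1)} .
\end{equation}

Up to a constant, the expansion of $G$ at $\xi$ is $t_2+\sum a_{jl}t_1^jt_2^l$, summed over $(j,l)\ne(0,0),(0,1)$. Put $A_v=\max(1,|a_{jl}|_v)$, multiplied by $2(D+1)^2$ if $v$ is infinite. Since $h(y)\le D^{O(1)}h(x)$, we have $\sum_v\log A_v\le D^{O(1)}h(x)$.

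By Hensel's lemma or Rouch\'e's theorem, $G=0$ defines $t_2$ as an analytic function of $t_1$ on the disc of radius
$$
r_v'=\min\big(r_v(x),\,r_v(y)/A_v^2\big),
$$
with $|t_2|_v<r_v(y)$ there. This parametrises a disc in $C$ inside the product of discs used in Lemma \ref{local}, and $\sum_v\log(1/r'_v)\le D^{O(1)}h(x)$. Restricting the frames of Lemma \ref{local}(2) and applying Cauchy's inequality gives
$$
-\nu h_{W'}(z)\le\nu D^{O(1)}+i\,D^{O(1)}h(x).
$$
By \eqref{bez} the right side is at most $\nu D^{O(1)}$.

(2) Apply (1), with $D$ replaced by a large power $D^r$, to $W=[\langle x,Ty\rangle]$ with $\|T\|\le1$ and to $W=L_2$. As $L_i\cdot C=ne_i$, we find that
$$
\langle x,Ty\rangle=\frac{(T_C,T)}{e_1}\,\tilde h(x)+O\Big(\frac{h(x)}{D^r}\Big),\qquad
h(y)=\frac{e_2}{e_1}\,h(x)+O\Big(\frac{h(x)}{D^r}\Big)
$$
once $h(x)>D^{O(r)}$. Since $n$, $e_1$, $e_2$ and $\|T_C\|$ are all at most $D^{O(1)}$, an absolute choice of $r$ gives the claim.

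(3) Apply (1) with $G=u_2-u_1$, $y=x$, $W=[|Tx|^2]$, $\frac12\le\|T\|\le1$ and $D=n^{10}$. The general case follows by homogeneity.
\end{proof}

\begin{remark}
For an absolute integer $m>c'$, Theorem \ref{main} has a consequence that does not mention heights. If $p>p_0(\varepsilon)$, then the non-CM points of degree at most $p^{1/2-\varepsilon}$ on $X_0(p^m)$ all lie in one class, and so do those on $\ns(p^m)$. Indeed, their adelic images have index at least $p^m$. The possible exception is a limitation of the method, which needs two points of large height to play against each other. We know of no example in which it occurs.
\end{remark}

\end{document}
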